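\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bM}{{\bf M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dG}{d\Gamma}
\newcommand{\rest}{{\rm rest}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}

\title{Spontaneous gap opening at a quadratic band degeneracy:\\
a quantum anomalous Hall insulator at arbitrarily weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a planar crystal with time reversal and $\pi/2$ rotation symmetry, two bands may be forced to touch quadratically. Sun, Yao, Fradkin and Kivelson predicted that, if the Fermi level lies at the touching point, an arbitrarily weak short-range interaction turns the crystal into a quantum anomalous Hall insulator. We prove this for the $N$-flavor version of their checkerboard model, for every small coupling $V>0$ and every $N\ge N_0(V)$. The results concern the exact many-body spectrum at finite $N$ and are uniform in the volume.
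\begin{enumerate}
\item Every ground state has long-range order of loop currents, which break time reversal.
\item The gapless band structure acquires a charge gap, bounded below by $c\,e^{-1/(\nu V)}$ with an explicit $\nu$.
\item The Hall conductance, in the sense of St\v{r}eda, is exactly quantized. One flux quantum applied to a flavor adds or removes exactly one fermion of that flavor, according to the direction of the currents.
\end{enumerate}
All three statements survive small real changes of the hopping, including disorder. The proof uses no reflection positivity. The case of a single flavor remains open.
\end{abstract}

\section{Introduction}

Keller, Marzuola, Osting and Weinstein \cite{KMOW} showed that the symmetries of the square lattice produce quadratic band degeneracies at the vertex $\bM=(\pi,\pi)$ of the Brillouin zone, much as honeycomb symmetry produces Dirac points. For a single particle, such a degeneracy is removed only by breaking a symmetry. A deformation splits it into Dirac points \cite{CW}, and a perturbation which is odd under time reversal opens a gap between bands with non-zero Chern numbers \cite{CWS}.

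\begin{question}\label{q}
Fill the bands below the degeneracy with fermions. Does the degeneracy survive a weak short-range interaction which respects every symmetry?
\end{question}

For the Dirac points of graphene the answer is yes \cite{GM}. At a quadratic degeneracy the density of states does not vanish, and Sun, Yao, Fradkin and Kivelson \cite{SYFK} predicted that the answer is no. On the basis of a one-loop calculation and mean-field theory, they argued that the fermions break time reversal by themselves and form an insulator with quantized Hall conductance, however small the coupling. This article proves their prediction when the number of fermion flavors is large but finite.

\subsection{A quick review of lattice fermions}

Let $\Lambda$ be a finite set of sites. The operators $\psi_{x,a}$, with $x\in\Lambda$ and flavor $a\in\{1,\dots,N\}$, obey the canonical anticommutation relations. A pair $(x,a)$ is a \emph{mode}. For a matrix $h$ on $\ell^2(\Lambda)$ put
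\[
\dG_a(h)=\sum_{x,y}h(x,y)\,\psi^*_{x,a}\psi_{y,a},\qquad \dG(h)=\sum_a\dG_a(h),\qquad Q_a=\dG_a(1).
\]
A state has the one-particle density matrix $\gamma(x,y)=N^{-1}\sum_a\langle\psi^*_{y,a}\psi_{x,a}\rangle$. It satisfies $0\le\gamma\le1$ and $\langle\dG(h)\rangle=N\Tr h\gamma$. Time reversal is complex conjugation in the occupation number basis, and an operator which it fixes is called \emph{real}. The lowest eigenvalue of a Hamiltonian $H$ is $E(H)$.

\subsection{Summary of results}

\begin{enumerate}
\item \emph{Theorem \ref{main}:} Fix any small $V>0$, and then $N$ large. On all large tori the following hold.

(A) The loop currents at any two points are almost perfectly correlated.

(B) Changing the number of fermions of any flavor costs at least $(1-\eps)\Delta$, where $\Delta\asymp e^{-1/(\nu V)}$.

(C) One flux quantum in flavor $b$ changes $Q_a$ by exactly $\pm\delta_{ab}$. The sign is fixed by the loop currents.

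\item \emph{Proposition \ref{coercive}:} The mean-field energy grows quadratically with the distance of the bond variables from two uniform configurations. Periodicity is not assumed, so nematic and modulated competitors are excluded.

\item \emph{Proposition \ref{order}:} This property passes to the exact ground states, pointwise and uniformly over a class of perturbations. The uniformity is what allows us to prove the gap.
\end{enumerate}

\subsection{Earlier work, and what remains open}

The prediction of \cite{SYFK} is supported by exact diagonalization and by density matrix renormalization group computations \cite{Wu,Sur,Zeng}. We know of no earlier proof, for any finite $N$. The rigorous theory of weakly interacting Chern insulators \cite{GMP,DS} starts from a band structure which already has a gap and already breaks time reversal.

Our extension to $N$ flavors is the usual one, due to Affleck and Marston \cite{AM}. The closest rigorous results concern Euclidean Gross--Neveu models at large $N$. For these, Kopper, Magnen and Rivasseau \cite{KMR} proved mass generation by a cluster expansion, and Fabbri and Goller \cite{FG} proved long-range order by reflection positivity and a Peierls argument. We know of no spatial reflection positivity for the checkerboard model.

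Several ingredients are classical. Concavity of $\Tr\sqrt{h^2}$ as a function of $h^2$ was used by Kennedy and Lieb \cite{KL}. Coarse-grained contours near a mean-field limit come from classical Kac models \cite{CP,BZ}. Our gluing of states is a many-body form of IMS localization, and Section \ref{sec:gap} uses the forest formula of \cite{BK,AR}.

Three limitations should be stated. First, $N_0$ depends on $V$, so the original case $N=1$ is not covered. Second, we prove a gap for charged excitations only, not for neutral ones. Third, the Hall conductance is defined by the St\v{r}eda formula, flavor by flavor, and we do not discuss the Kubo formula.

\subsection{Outline of the paper}

Section \ref{sec:model} introduces the model and states Theorem \ref{main}.

\noindent Section \ref{sec:mf} solves the mean-field problem.

\noindent Section \ref{sec:order} proves long-range order. A weak measurement of the bonds produces classical contours, and a contour is erased by mixing the state with its time reverse and with a mean-field state.

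\noindent Section \ref{sec:gap} proves the gap and the quantization. One flavor is integrated out, and the others are controlled by the energy estimates of Section \ref{sec:order}.

\subsection{Notation}

\begin{enumerate}
\item Distances on lattices and tori are in the maximum norm.
\item Positive constants $c,C$ may depend on the hopping amplitudes, on $V$ and on parameters fixed earlier in a proof. They never depend on $N$ or on the size $L$ of the torus.
\item $o(1)$ is a quantity which tends to zero as $\min(N,L,1/w_0)\to\infty$, where $w_0$ is defined in Section \ref{sec:H}. No relation among $N$, $L$ and $w_0$ is assumed.
\end{enumerate}

\section{The Checkerboard Lattice and the Hamiltonian}\label{sec:model}

\subsection{The band structure}

Let $\Lambda_A=(\Z/L\Z)^2$, $\Lambda_B=\Lambda_A+(\frac12,\frac12)$ and $\Lambda=\Lambda_A\cup\Lambda_B$. The \emph{cell} $u\in\Lambda_A$ consists of the sites $u$ and $u+(\frac12,\frac12)$. We draw it as the unit square centered between them. The nearest neighbor bonds are $(u,u+\delta)$ with $\delta\in\{\pm\frac12\}^2$.

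Fix $t,t'>0$. On either sublattice let $d$ be the convolution operator with symbol $d(k)=2t'(\cos k_1-\cos k_2)$. For a complex bond field $b=(b_{u,\delta})$ define
\[
h[b]=\begin{pmatrix}d&B\\B^*&-d\end{pmatrix},\qquad B(u,u+\delta)=b_{u,\delta}.
\]
Up to sign conventions, $h_0=h[t]$ is the hopping matrix of \cite{SYFK} with $t''=-t'$. Put $p_\delta=-{\rm sgn}(\delta_1\delta_2)$ and
\[
f_0=\cos\tfrac{k_1}2\cos\tfrac{k_2}2,\quad f_1=\sin\tfrac{k_1}2\cos\tfrac{k_2}2,\quad f_2=\cos\tfrac{k_1}2\sin\tfrac{k_2}2,\quad f_3=\sin\tfrac{k_1}2\sin\tfrac{k_2}2 .
\]
For real $r$ and $m$, the operator $h[r+imp]^2$ has the scalar symbol $\mu^2$, where
\[
\mu(k)=\big(d(k)^2+16r^2f_0^2+16m^2f_3^2\big)^{1/2}.
\]
The two bands $\pm\mu$ of $h_0$ meet only at $\bM$, and there
\[
\mu(\bM+\kappa)=\sqrt{t'^2(\kappa_1^2-\kappa_2^2)^2+t^2\kappa_1^2\kappa_2^2}+\mathcal O(|\kappa|^4).
\]
To leading order this is the normal form of \cite{KMOW}. Let $[\,\cdot\,]$ denote the average over the Brillouin zone.

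\begin{lemma}[Gap equation]\label{gapeq}
For every $V>0$ the function $\varphi(r,m)=4V^{-1}((r-t)^2+m^2)-[\mu]$ has a unique minimizer $(t_*,m)$ in $[0,\infty)^2$. It satisfies $m>0$, $t\le t_*\le t+V/2$ and
\begin{equation}\label{eq:gap}
2V[f_3^2/\mu]=1,\qquad 2V[f_0^2/\mu]=1-t/t_* .
\end{equation}
As $V\to0$, both $m$ and $\Delta=\min_k\mu(k)$ are bounded above and below by constant multiples of $e^{-1/(\nu V)}$, where
\[
\nu=\frac1{4\pi^2}\int_0^{2\pi}\big(t'^2\cos^22\theta+\tfrac14t^2\sin^22\theta\big)^{-1/2}d\theta .
\]
\end{lemma}

\begin{proof}
The function $\varphi$ tends to infinity at infinity and is strictly convex in $(r^2,m^2)$. It decreases in $r$ on $[0,t]$. Its derivative in $m^2$ is $4/V-8[f_3^2/\mu]$. This equals $-\infty$ at $m=0$, because $|\kappa|^{-2}$ is not integrable in the plane. So the minimizer is an interior critical point, which gives \eqref{eq:gap}. The bound on $t_*$ follows from $t_*f_0^2/\mu\le\frac14$.

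Finally, polar coordinates at $\bM$ give $2[f_3^2/\mu]=(\nu+\mathcal O(V))\log(1/m)+\mathcal O(1)$, and $\mu^2$ is comparable to $|\kappa|^4+m^2$.
\end{proof}

The exponent agrees with the one predicted in \cite{SYFK}. At a Dirac point the corresponding integral converges, and $m$ would vanish for small $V$. From now on $(r,m)=(t_*,m)$, and
\[
b^\pm=t_*\pm imp,\qquad h_\pm=h[b^\pm],\qquad x^\pm=(t-b^\pm)/V\in\C^4=\R^8 .
\]

\subsection{The interaction and the flux}\label{sec:H}

Let $\chi_{u,\delta}=N^{-1}\sum_a\psi^*_{u+\delta,a}\psi_{u,a}$. The self-adjoint real and imaginary parts of the four operators $\chi_{u,\delta}$ form a vector $X_u=(X_u^1,\dots,X_u^8)$. We write $X_u^i=N^{-1}\dG(\beta_u^i)$, and note that $\|X_u^i\|\le\frac12$. The Hamiltonian is
\begin{equation}\label{eq:H}
H=\dG(h_0+h_1)-VN\sum_u|X_u|^2 .
\end{equation}
Here $h_1$ is any real symmetric matrix with $|h_1(x,y)|\le w_0$ and $h_1(x,y)=0$ for $|x-y|>1$. It may represent a chemical potential, strain, particle-hole asymmetry or disorder.

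The operator $H$ is real and commutes with each $Q_a$. For $N=1$ the interaction equals $V\sum(n_x-\frac12)(n_y-\frac12)$, summed over nearest neighbors, plus a constant. This is the repulsion considered in \cite{SYFK}. Our order parameter is the normalized bond current
\[
O_u=-\frac Vm\,{\rm Im}\,\chi_{u,(\frac12,-\frac12)} .
\]
It is odd under time reversal, and it equals $\pm1$ when $X_u$ is replaced by $x^\pm$.

To put \emph{one flux quantum in flavor $b$}, take a uniform magnetic field $2\pi/L^2$ on the torus. Multiply each $\psi^*_{x,b}\psi_{y,b}$, in $H$ and in $X_u$, by its Peierls phase $e^{iA(x,y)}$. Different gauges give unitarily equivalent operators.

\begin{lemma}\label{onebody}
There is a sign $\varsigma$ with the following property. Let $\sigma=\pm$, let $0<\Delta'<\Delta$, and let $L$ be large. With or without a flux quantum, $h_\sigma$ has no spectrum in $[-\Delta',\Delta']$. The number $Q^\sigma$ of its negative eigenvalues is $L^2$ without flux and $L^2+\varsigma\sigma$ with flux. The imaginary time propagator in its Fermi sea satisfies
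\begin{equation}\label{eq:G}
|G_\sigma(x,s;y,s')|\le Ce^{-\Delta'|s-s'|-c|x-y|}.
\end{equation}
\end{lemma}

\begin{proof}
The off-diagonal symbol $4(t_*f_0\pm imf_3)$ of $h_\pm$ vanishes only at $(\pi,0)$ and $(0,\pi)$. These zeros are simple, and $d$ has opposite signs at them. So the lower bands of $h_+$ and $h_-=\overline{h_+}$ have opposite Chern numbers, of modulus one.

We use two standard facts about a periodic finite range hopping matrix in a small flux $\phi$ per cell. The edges of a spectral gap are continuous in $\phi$ \cite{Be}. The number of states per cell below the gap changes by the Chern number times $\phi/2\pi$; this is the St\v{r}eda formula \cite{St,PS}. The choice $\phi=2\pi/L^2$ gives the first two claims.

Up to sign, $G_\sigma$ is the kernel of $e^{-|s-s'||h_\sigma|}$ times the positive or negative spectral projection. A contour integral and the Combes--Thomas estimate give \eqref{eq:G}.
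\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
There is $V_*=V_*(t,t')>0$ with the following property. For every $V\in(0,V_*)$ and $\eps\in(0,1)$ there is $N_0$ such that the following hold whenever $N\ge N_0$, $L\ge N_0$ and $w_0\le1/N_0$.
\begin{enumerate}
\item[(A)] Without flux, every ground state of $H$ satisfies $|\langle O_uO_v\rangle-1|\le\eps$ for all $u,v$.
\item[(B)] Without flux, every eigenvector with energy below $E(H)+(1-\eps)\Delta$ has $Q_a=L^2$ for all $a$.
\item[(C)] Put one flux quantum in flavor $b$. Every joint eigenvector of $H,Q_1,\dots,Q_N$ with energy below $E(H)+(1-\eps)\Delta$ has $Q_a=L^2$ for $a\ne b$, and $Q_b=L^2+\varsigma\sigma$ for some sign $\sigma$. If it is a ground state, then $|\langle O_u\rangle-\sigma|\le\eps$ for all $u$.
\end{enumerate}
\end{thm}

\begin{remark}
Part (C) says that the matrix of St\v{r}eda coefficients, the charge of flavor $a$ induced per flux quantum of flavor $b$, is exactly $\varsigma\sigma\delta_{ab}$. The sum of its entries is the Hall conductance $\pm N$, in units of $e^2/h$. At $V=0$ and $h_1=0$ the charge gap is $\mathcal O(L^{-2})$. So (B) answers Question \ref{q} in the negative for this model.
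\end{remark}

In the proofs, $(t_*,m)$ denotes the minimizer of $\varphi$ with $[\,\cdot\,]$ replaced by the average over the $L^2$ momenta of the torus. By uniform convergence and uniqueness it differs by $o(1)$ from the minimizer in Lemma \ref{gapeq}. It therefore satisfies \eqref{eq:gap} on the torus, and Lemma \ref{onebody} is unaffected.

\section{The Mean-Field Energy Has Two Non-degenerate Minima}\label{sec:mf}

For a matrix $0\le\gamma\le1$ put $X_u^i(\gamma)=\Tr\beta_u^i\gamma$ and
\[
\cE(\gamma)=\Tr h_0\gamma-V\sum_u|X_u(\gamma)|^2 .
\]
Let $\gamma_\pm$ be the negative spectral projection of $h_\pm$, so that $\gamma_-=\overline{\gamma_+}$. For a field $\xi=(\xi_u)$ with values in $\R^8$, define the \emph{excess}
\[
e_u(\xi)=\min_{\sigma=\pm}\ \sum_{|v-u|\le1}|\xi_v-x^\sigma|^2 .
\]
Let $\sigma_u(\xi)$ be the minimizing sign, with $+$ in case of a tie. If two adjacent cells have different signs, then
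\begin{equation}\label{eq:c1}
e_u+e_v\ge c_1:=\tfrac12|x^+-x^-|^2 .
\end{equation}

\begin{prop}\label{coercive}
There is $V_*>0$ such that, for $0<V<V_*$ and $L$ large, $X_u(\gamma_\pm)=x^\pm$ and
\[
\cE(\gamma)-\cE(\gamma_+)\ge c\sum_ue_u(X(\gamma))\qquad\text{for all }0\le\gamma\le1 .
\]
\end{prop}

\begin{proof}
Let $g$ be the convolution kernel with symbol $1/(4\mu)$, and let $\mathcal G$ be the $4\times4$ matrix $(g(\delta-\delta'))$. Its eigenvectors are $1$, ${\rm sgn}\,\delta_1$, ${\rm sgn}\,\delta_2$ and $p$, with eigenvalues $\lambda_j=[f_j^2/\mu]$, $j=0,1,2,3$. Since $\gamma_\pm=\frac12(1-h_\pm/\mu)$, equations \eqref{eq:gap} give $X_u(\gamma_\pm)=-2\mathcal Gb^\pm=x^\pm$.

The functions $f_1$ and $f_2$ vanish at $\bM$, so $f_1^2/\mu$ and $f_2^2/\mu$ are bounded independently of $V$. We choose $V_*$ so that $2V\lambda_1=2V\lambda_2\le\frac12$.

Given $\gamma$, let $b=t-VX(\gamma)$, which is a bounded field. As $\Tr h[b]=0$,
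\[
\cE(\gamma)=V^{-1}\|b-t\|^2+\Tr h[b]\gamma\ \ge\ V^{-1}\|b-t\|^2-\tfrac12\Tr|h[b]| .
\]
For $y\ge0$ and $y'>0$ in a bounded interval,
\[
\sqrt y\le\tfrac12\big(\sqrt{y'}+y/\sqrt{y'}\big)-c(y-y')^2 .
\]
Apply this to the eigenvalues of $h[b]^2$ and $\mu^2$, and sum with the squared overlaps of the eigenvectors as weights. The diagonal blocks of $h[b]^2$ are $d^2+BB^*$ and $d^2+B^*B$. We obtain
\begin{equation}\label{eq:sos}
\cE(\gamma)\ge{\rm const}+\sum_{x\in\Lambda}q(b_x)+c\,\|h[b]^2-\mu^2\|_{HS}^2,\qquad q(z)=\frac{|z-t|^2}{2V}-\langle z,\mathcal Gz\rangle .
\end{equation}
Here $b_x\in\C^4$ lists the four bonds at $x$. Equality holds for $\gamma=\gamma_+$.

By \eqref{eq:gap} and the choice of $V_*$, the function $q$ is constant in the direction $p$, and
\[
q(z)-q(b^+)\ge c\dist(z,t_*+\C p)^2 .
\]
The last term of \eqref{eq:sos} controls the remaining direction. The off-diagonal block of $h[b]^2$ is $dB-Bd$. If $n$ is a unit lattice vector with $n\cdot\delta>0$, its entry at $(u,u+\delta+n)$ is $\pm t'(b_{u+n,\delta}-b_{u,\delta})$. The entry of $h[b]^2-\mu^2$ at $(u,u+2\delta)$ is $b_{u,\delta}\overline{b_{u+2\delta,-\delta}}-t_*^2-m^2$.

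Hence there are $z_u\in\C$ and $r_u\ge0$, with $\sum r_u^2\le C(\cE(\gamma)-\cE(\gamma_+))$, such that
\[
b_v=t_*+z_up+\mathcal O(r_u)\quad\text{for }|v-u|\le1,\qquad |t_*\pm z_u|^2=t_*^2+m^2+\mathcal O(r_u).
\]
The difference and the sum of the last two equations give ${\rm Re}\,z_u=\mathcal O(r_u)$ and $|z_u|^2=m^2+\mathcal O(r_u)$. Thus $z_u=\pm im+\mathcal O(r_u)$, and $e_u(X(\gamma))\le Cr_u^2$.
\end{proof}

\section{Non-degenerate Minima Imply Long-Range Order}\label{sec:order}

Fix $R\ge1$. In this section
\[
\widetilde H=H+\sum_uW_u ,
\]
with or without a flux quantum. Each $W_u$ is a self-adjoint polynomial of degree at most four in the $X_v$ with $|v-u|\le1$. Its coefficients are bounded by $R$, and it is a real operator when there is no flux.

\begin{prop}\label{order}
Let $Y$ be a polynomial in the components of $X_u$ and $X_v$, with bounded degree and coefficients. Assume that it vanishes at $(x^+,x^+)$ and at $(x^-,x^-)$. Then $\|Y\Psi\|=o(1)$, uniformly in $u$, $v$, the $W$'s and the normalized ground state $\Psi$ of $\widetilde H$.
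\end{prop}

Theorem \ref{main}(A) is the case $Y=O_uO_v-1$.

\subsection{A joint measurement of the bond variables}

Let $\lambda\ge1$ and $\alpha>0$ be constants, to be chosen in this order. Let
\[
\phi(y)=z^{-1/2}\exp\big(-\alpha\lambda N(1-\cos y)\big)
\]
be normalized in $L^2([-\pi,\pi])$, so that $z\ge cN^{-1/2}$. For fixed $i$ the operators $X_u^i$ live on disjoint bonds and commute. For a field $\xi$ with components in $[-\pi,\pi]$ put
\[
K_\xi=K^8_\xi\cdots K_\xi^1,\qquad K_\xi^i=\prod_u\phi(X_u^i-\xi_u^i).
\]
The map $\mathcal V\colon\Psi\mapsto(K_\xi\Psi)_\xi$ is an isometry. Let $\mathbb P$ be the probability measure with density $\|K_\xi\Psi\|^2$.

A single factor of $\mathcal V$ is the map $\Psi\mapsto e^{-X\partial_\xi}(\Psi\otimes\phi)$. It intertwines $X$ with $\xi$ up to $\mathcal O(N^{-1/2})$. It commutes with another component $X'$ up to $\|[X,X']\|\,\|\phi'\|_2=\mathcal O(N^{-1/2})$, and only boundedly many of these commutators are non-zero. Therefore
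\begin{equation}\label{eq:meas}
\|\xi_u^i\,\mathcal V-\mathcal VX_u^i\|\le CN^{-1/2}.
\end{equation}

For a set $\Omega$ of cells define the pinning term
\[
D_{\xi,\Omega}=\lambda N\sum_{i=1}^8\sum_{u\in\Omega}\big(1-\cos(X_u^i-\xi_u^i)\big)\ \ge\ \frac{\lambda N}8\sum_{u\in\Omega}|X_u-\xi_u|^2 .
\]
The next lemma says that an outcome is improbable if pinning to it costs energy.

\begin{lemma}\label{LD}
For every $\lambda$ and every $g_0>0$ one can choose $\alpha$ so that, for $N$ large and all $\Omega$,
\[
\mathbb P\big(E(\widetilde H+D_{\xi,\Omega})-E(\widetilde H)\ge g_0N|\Omega|\big)\le e^{-cN|\Omega|}.
\]
\end{lemma}

\begin{proof}
The event depends only on $\xi|_\Omega$. Integrate out the variables $\xi^8$ outside $\Omega$, then the variables $\xi^7$ at distance more than $1$ from $\Omega$, and so on. At each step the corresponding factors commute with the later factors that remain, and they integrate to the identity. We may thus assume that only the $8$-neighborhood $\Omega'$ of $\Omega$ is measured. Then
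\[
K_\xi=z^{-4|\Omega'|}e^{-\alpha D_8}\cdots e^{-\alpha D_1},\qquad D:=\sum_iD_i=D_{\xi,\Omega'}\ge D_{\xi,\Omega}.
\]

Let $F=\sum_SF_S$, where $F_S$ is even and acts on the set $S$ of modes. Put
\[
\|F\|_{\rm loc}=\sup_j\sum_{S\ni j}e^{|S|}\|F_S\|,\qquad |F|_r=\sum_Se^{r|S|}\|F_S\| .
\]
For $0\le r'<r\le1$ we have
\[
|[F,F']|_{r'}\le\frac{2\|F\|_{\rm loc}|F'|_r}{e(r-r')} .
\]
So the $n$-fold commutator is bounded in $|\cdot|_{r-1/9}$ by $n!\,(18\|F\|_{\rm loc})^n|F'|_r$. If $\|F\|_{\rm loc}\le C$ and $|s|\le c$, it follows that
\[
|e^{sF}F'e^{-sF}-F'|_{r-1/9}\le C|s|\,|F'|_r .
\]

Each $X_u^i$ is an average over flavors of two-mode operators. Expanding the cosine, we find $\|\widetilde H\|_{\rm loc}\le C$, $\|D_i\|_{\rm loc}\le C$ and $|D_i|_1\le CN|\Omega|$. Let
\[
U(s)=e^{-sD_8}\cdots e^{-sD_1}e^{-s\widetilde H}e^{s(\widetilde H+D)} .
\]
Then $U'(s)U(s)^{-1}$ is a conjugate of $D$ minus a sum of conjugates of the $D_i$, with at most nine conjugations in each. Its norm is at most $CsN|\Omega|$. Hence $\|U(\alpha)\|\le e^{C\alpha^2N|\Omega|}$. On the event in question,
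\[
\|e^{-\alpha D_8}\cdots e^{-\alpha D_1}\Psi\|=\|U(\alpha)e^{-\alpha(\widetilde H+D-E(\widetilde H))}\Psi\|\le e^{(C\alpha^2-\alpha g_0)N|\Omega|}.
\]
Take $\alpha$ small. The normalization and the integral over $\xi$ contribute at most $(CN)^{C|\Omega|}$.
\end{proof}

\subsection{Erasing contours}

Fix $\xi$, and write $e(S)=\sum_{u\in S}e_u(\xi)$. A \emph{contour} is a connected component of the union of the edges which separate cells with different signs $\sigma_u$. It is \emph{wrapping} if its lift to $\R^2$ has an unbounded component.

If $\mathcal C$ is not wrapping, each of its lifts is a finite graph with even degrees, and so bounds a finite set of cells. Let $\zeta_{\mathcal C}(u)=(-1)^n$, where $n$ is the number of lifts which enclose $u$. This function changes sign exactly across $\mathcal C$.

Let $\theta$ be a function on the torus with values in $[0,\pi/2]$. Let $U$ be a closed set containing the $5$-neighborhood of its support. Assume one of the following:
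\begin{enumerate}
\item[(i)] $U$ is connected and meets no wrapping contour;
\item[(ii)] every wrapping contour lies in $U$, and every component of $U$ contains one.
\end{enumerate}
Let $I$ be the set of cells $u$ such that $\theta=\pi/2$ within distance $5$ of $u$. Consider the cells outside $I$ which meet $U$, or touch a contour that meets $U$. Let $\cL$ be the $10$-neighborhood of this set of cells. Put $\Omega=I\cup\cL$ and $\|\nabla\theta\|^2=\sum_{|x-y|\le1}|\theta(x)-\theta(y)|^2$, the sum running over pairs of sites.

\begin{lemma}\label{surgery}
There are $\lambda,c,C$, depending only on $t,t',V$, such that
\[
E(\widetilde H+D_{\xi,\Omega})-E(\widetilde H)\ge N\big(c\,e(I)-C\,e(\cL)-C\|\nabla\theta\|^2-o(1)|\Omega|\big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the region to be reversed.} There is a sign field $\hat\sigma$ which equals $\sigma$ on $U$ and changes sign exactly across the contours meeting $U$. In case (i) take $\pm\prod\zeta_{\mathcal C}$, over the contours meeting $U$. In case (ii) take $\sigma\prod\zeta_{\mathcal C}$, over the contours missing $U$. Each of the latter $\zeta_{\mathcal C}$ equals $1$ on $U$, because the components of $U$ have unbounded lifts. Let $M$ be the set of sites in the cells where $\hat\sigma=-1$.

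\emph{Step 2: a trial state.} Suppose first that there is no flux. Let $\rho$ be a ground state of $\widetilde H+D_{\xi,\Omega}$ with definite particle number, and let $\gamma$ be its one-particle density matrix. Take three independent copies $\psi',\psi'',\psi'''$ of the fermions. Put the first in the state $\rho$, the second in its time reverse, and the third in the Fermi sea of $h_+$. The operators
\[
\cos\theta\,(1_{M^c}\psi'+1_M\psi'')+\sin\theta\,\psi'''
\]
obey the anticommutation relations, so they define a state $\rho'$.

Write $\gamma^M=1_{M^c}\gamma1_{M^c}+1_M\overline\gamma1_M$. The one-particle density matrix of $\rho'$ is the first of the two matrices
\[
\gamma'=\cos\theta\,\gamma^M\cos\theta+\sin\theta\,\gamma_+\sin\theta,\qquad
\gamma''=\sin\theta\,\gamma\sin\theta+\cos\theta\,\gamma_+^M\cos\theta .
\]
The second satisfies $0\le\gamma''\le1$. It holds the part of $\gamma$ which has been cut out.

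\emph{Step 3: the cost of gluing.} Write $\cE=\sum_u\cE_u$, where $\cE_u$ is $-V|X_u|^2$ plus the hopping terms attached to the cell $u$. Then $\cE_u$ is invariant under conjugation, and it involves only the set $Z_u$ of sites within distance $2$ of $u$. Consider
\[
\ell_u=\cE_u(\gamma')+\cE_u(\gamma'')-\cE_u(\gamma)-\cE_u(\gamma_+).
\]
There are four cases.
\begin{enumerate}
\item[(a)] If $u\in I$, then $\gamma'=\gamma_+$ and $\gamma''=\gamma$ on $Z_u$. So $\ell_u=0$.
\item[(b)] If $\hat\sigma$ is constant on $Z_u$ and $\theta=0$ there, then again $\ell_u=0$. This covers all $u\notin\Omega$.
\item[(c)] If $u\notin I$ and $\hat\sigma$ is not constant on $Z_u$, we use $\ell_u\le C$. By \eqref{eq:c1} there are at most $Ce(\cL)$ such cells.
\item[(d)] Otherwise $u\in\cL$ and $\hat\sigma=\sigma_u$ on $Z_u$. Let $\tilde\gamma$ be $\gamma'$ if $\sigma_u=+$, and $\overline{\gamma'}$ if $\sigma_u=-$. On $Z_u$,
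\[
(\tilde\gamma+\gamma'')(x,y)=\cos(\theta(x)-\theta(y))\,(\gamma+\gamma_{\sigma_u})(x,y).
\]
The hopping terms are linear. For the interaction, the parallelogram law gives
\[
\ell_u\le\tfrac V2|X_u(\gamma)-x^{\sigma_u}|^2+C\max_{x,y\in Z_u}|\theta(x)-\theta(y)|^2 .
\]
\end{enumerate}
Put $J=\sum_{u\in\Omega}\langle|X_u-\xi_u|^2\rangle_\rho$. The four cases give
\[
\sum_u\ell_u\le C\big(e(\cL)+\|\nabla\theta\|^2+J\big).
\]
Also $X(\gamma'')=X(\gamma)$ within distance $1$ of $I$. So Proposition \ref{coercive} gives $\cE(\gamma'')-\cE(\gamma_+)\ge c\,e(I)-CJ$. Therefore
\begin{equation}\label{eq:gain}
\cE(\gamma')-\cE(\gamma)\le-c\,e(I)+C\big(e(\cL)+\|\nabla\theta\|^2+J\big).
\end{equation}

\emph{Step 4: the many-body energy.} The terms of $\widetilde H$ attached to cells outside $\Omega$ are real, so they have the same expectation in $\rho$ and $\rho'$. For $u\in\Omega$ we use
\[
\langle|X_u|^2\rangle_{\rho'}\ge|X_u(\gamma')|^2,\qquad \langle|X_u|^2\rangle_\rho\le|X_u(\gamma)|^2+\langle|X_u-\xi_u|^2\rangle_\rho .
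\]
The terms coming from $h_1$ and $W_u$ contribute $o(1)N|\Omega|$. Hence
\[
E(\widetilde H)\le\langle\widetilde H\rangle_{\rho'}\le\langle\widetilde H\rangle_\rho+N\big(\cE(\gamma')-\cE(\gamma)+VJ+o(1)|\Omega|\big).
\]
Insert \eqref{eq:gain}. For $\lambda$ large, all the terms containing $J$ are together bounded by $\langle D_{\xi,\Omega}\rangle_\rho$. This proves the lemma without flux.

\emph{Step 5: the flux.} The flux acts on only one flavor. So removing the phase from a bond changes $\widetilde H$ and $D_{\xi,\Omega}$ by at most $C|e^{iA}-1|$ in norm.

Suppose $|\Omega|\ge L/4$. In the Landau gauge $\sum|e^{iA}-1|\le CL$. We can therefore remove the flux at a cost $C|\Omega|$.

Otherwise we are in case (i), and $\Omega$ is connected and lies in a square of side $r\le|\Omega|<L/4$. Outside this square $\hat\sigma$ is constant. Exchanging the roles of $+$ and $-$ if necessary, we may assume that it equals $+$ there. Then $\rho'$ agrees with $\rho$ outside the square, so the terms there need not be real. Choose a gauge with $|A|\le Cr/L^2$ near the square. Removing these phases costs $Cr^3/L^2\le C|\Omega|$.

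In both cases the additional error is $o(1)N|\Omega|$.
\end{proof}

\subsection{Proof of Proposition \ref{order}}

Fix $0<\delta<c_1/2$. We show that
\begin{equation}\label{eq:goal}
\mathbb P(e_u>\delta)=o(1),\qquad\mathbb P(\sigma_u\ne\sigma_v)=o(1).
\end{equation}
By \eqref{eq:meas}, this gives $\|Y\Psi\|^2\le C\delta+o(1)$ with $C$ independent of $\delta$, and the proposition follows.

Let $q$ be a large integer, $K=q^2$, and $K_1>16K/c_1$ an integer. Let $w\ge4K_1+40$ and $\ell=3qw$. Divide the torus into rectangular \emph{blocks} with sides between $\ell/2$ and $\ell$. A block is \emph{heavy} if its total excess is greater than $K$. Two heavy blocks are linked if their distance is at most $6\ell$, and a \emph{cluster} is a linked component of heavy blocks.

Call a contour \emph{long} if it has more than $K_1$ edges. By \eqref{eq:c1}, any connected piece with $K_1$ edges carries an excess greater than $4K$, spread over at most four blocks. So each point of a long contour is within distance $\ell$ of a heavy block, and all these blocks belong to one cluster.

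\emph{Clusters are improbable.} If there is no wrapping contour, let $\Gamma$ be any cluster. Otherwise let $\Gamma$ be the union of the clusters which carry wrapping contours. Suppose $\Gamma$ has $n$ blocks, and let $r(x)=\dist(x,\Gamma)$.

The region $4\ell<r\le5\ell$ meets at most $Cn$ blocks, none of them heavy. So one of the $q$ disjoint layers
\[
\{r_0-w<r\le r_0+2w\},\qquad r_0=4\ell+(3j+1)w,\quad 0\le j<q,
\]
has excess at most $CKn/q$. Let $\theta$ decrease linearly in $r$, from $\pi/2$ at $r_0$ to $0$ at $r_0+w$. Let $U=\{r\le r_0+w+5\}$. Then (i) or (ii) holds.

The long contours which meet $U$ lie in $\{r\le\ell\}$, so $\cL$ is contained in the chosen layer. Moreover $e(I)\ge Kn$ and $\|\nabla\theta\|^2\le Cn\ell/w\le Cnq$. Lemma \ref{surgery} gives an energy difference of at least
\[
Nn\big(cq^2-Cq-o(1)\big),
\]
where $c$ and $C$ do not depend on $q$ or $w$. Fix $q$ so that $cq^2-Cq\ge2$. This fixes $K$ and $K_1$ and leaves $w$ free.

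Enlarging $\Omega$ to $\{r\le5\ell\}$ only increases the energy difference. By Lemma \ref{LD}, with $g_0\le c\ell^{-2}$, each given $\Gamma$ occurs in this way with probability at most $e^{-cNn}$.

There are at most $C^n$ clusters of $n$ blocks through a given block. A cluster which carries a wrapping contour has $n\ge cL/\ell$. So the probability that a wrapping contour exists is at most
\[
\exp\Big(C(L/\ell)^2\sum_{n\ge cL/\ell}C^ne^{-cNn}\Big)-1=o(1).
\]
Suppose next that there is no wrapping contour, but that a heavy block lies within $3\ell$ of $u$, or a long contour has $\zeta_{\mathcal C}(u)=-1$. Then some cluster with $n$ blocks lies within $Cn\ell$ of $u$. This has probability at most $\sum_nCn^2C^ne^{-cNn}=o(1)$.

\emph{Small deviations are improbable.} Suppose that $e_u>\delta$ and that no heavy block lies within $3\ell$ of $u$. The ball of radius $\ell$ about $u$ then has excess at most $CK$, and it meets no long contour.

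Choose a large integer $q'$ and a large $r_1\ge K_1+40$. Then choose $w$ so that $\ell\ge r_1^{3q'}$. For some $0\le j<q'$, the annulus $r_1^{3j}<|x-u|\le r_1^{3j+3}$ has excess at most $CK/q'$. Let $\theta$ decrease from $\pi/2$ to $0$, linearly in $\log|x-u|$, between the radii $r_1^{3j+1}$ and $r_1^{3j+2}$. Let $U$ be the $5$-neighborhood of its support.

Then $\cL$ lies in the annulus and $\|\nabla\theta\|^2\le C/\log r_1$. Lemma \ref{surgery} gives an energy difference of at least
\[
N\big(c\delta-CK/q'-C/\log r_1-o(1)\big)\ge cN\delta/2 .
\]
Apply Lemma \ref{LD} to the ball of radius $\ell$, with $g_0\le c\delta\ell^{-2}$. This fixes $g_0$, and hence $\alpha$, and proves the first claim in \eqref{eq:goal}.

Finally, suppose that $\sigma_u\ne\sigma_v$ and that no contour is wrapping. Then some $\zeta_{\mathcal C}$ equals $-1$ at $u$ or at $v$. Long contours were treated above. If $\mathcal C$ is not long, then by \eqref{eq:c1} a cell within $K_1+1$ of $u$ or $v$ has excess greater than $\delta$. This proves the second claim.\qed

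\section{Order Implies a Charge Gap and a Quantized Hall Response}\label{sec:gap}

Fix a flavor $a$, and write $E=E(H)$. A flux quantum may be present, in this flavor or in another. Let $X_u'$ and $O_u'$ be $X_u$ and $O_u$ with the term of flavor $a$ omitted. For either sign $\sigma$,
\begin{equation}\label{eq:split}
H=H_\rest+\dG_a(h_\sigma)+\sum_uV_u^\sigma,\qquad V_u^\sigma=-2V\,(X_u'-x^\sigma)\cdot\dG_a(\beta_u)+o(1).
\end{equation}
The operator $H_\rest$ does not involve flavor $a$. The last term in $V^\sigma_u$ comes from $h_1$ and from $-VN^{-1}|\dG_a(\beta_u)|^2$. It is a charge conserving polynomial in the fields of flavor $a$ near $u$, with coefficients $o(1)$.

The perturbation $V_u^\sigma$ is not small in norm, and it is of order one throughout a droplet of the opposite phase. A droplet is suppressed only in proportion to its boundary. We must therefore avoid any estimate which grows with its volume.

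\subsection{An energy inequality}

Call an operator \emph{negligible} if it has one of the forms
\[
\tfrac12(P_1P_2+P_2P_1)\qquad\text{or}\qquad i[H_\rest,P_1].
\]
Here $P_1$ and $P_2$ are real affine functions, with bounded coefficients, of $X_u'$ and $X_v'$ respectively, and $|u-v|\le1$. In the first form we require that $P_1(x^\pm)P_2(x^\pm)=0$.

\begin{lemma}\label{null}
Fix $R$. Let $Y_1,\dots,Y_n$ be negligible operators at mutual distances at least $10$, and let $z_j\in[-R,R]$. Then
\[
H+\sum_jz_jY_j\ge E-o(1)\,n .
\]
\end{lemma}

\begin{proof}
After doubling $R$ and averaging two inequalities, we may treat the two forms separately. Replacing $X'$ by $X$ and $H_\rest$ by $H$ changes each $Y_j$ by $\mathcal O(1/N)$.

For the first form, let $\overline{Y_j}$ be the time-reversed polynomial, which also vanishes at $x^\pm$. For any $\delta>0$,
\[
z_jY_j\ge-\delta-R^2\delta^{-1}(Y_j^2+\overline{Y_j}^{\,2}).
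\]
The operator $\widetilde H=H-R^2\delta^{-1}\sum_j(Y_j^2+\overline{Y_j}^{\,2})$ is of the type considered in Section \ref{sec:order}. Evaluate it in its own ground state and apply Proposition \ref{order} to each term. This gives $E(\widetilde H)\ge E-o(1)n$.

For the second form, let $Y_j=i[H,P_{1,j}]$ and $F=\sum_jz_jP_{1,j}$. Then $e^{-iF}He^{iF}$ differs from $H+\sum_j z_jY_j$ by at most $\|[F,[F,H]]\|\le CR^2n/N$.
\end{proof}

\subsection{Walls in imaginary time}

Let $T=AL^2$, where $A\ge5$ is an integer to be chosen independently of $N$ and $L$. Let $\Psi,\Psi'$ be unit vectors on which $Q_a$ has the value $Q$. We study
\[
\cA=\langle\Psi',e^{-T(H-E)}\Psi\rangle .
\]
A \emph{box} $B=(u,j)$ is the cell $u$ times the interval $[j,j+1]$, where $0\le j<T$. For each box insert, at time $j$, the identity
\[
1=\sum_{\sigma_B=\pm}\tfrac12(1+\sigma_BO_u').
\]
The operators $O_u'$ commute. This writes $\cA$ as a sum over \emph{label} configurations $(\sigma_B)$, with complex weights.

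A \emph{wall} $W$ is a connected component of the union of the faces between boxes with different labels. Its size $|W|$ is its number of faces. It is \emph{giant} if $|W|\ge L^2$.

A wall which is not giant misses some layer $\{j={\rm const}\}$ of boxes, and it does not cross some column $\{u={\rm const}\}$. Elementary loops of boxes cross it an even number of times. So do the non-contractible loops in a layer which it misses. Hence there is a function $\zeta_W=\pm1$ on boxes which changes sign exactly across $W$. Normalize it to be $1$ on the column. It is then $1$ on every layer which $W$ misses. Put $\Int W=\{\zeta_W=-1\}$. We need two facts.
\begin{enumerate}
\item Every box of $\Int W$ is within distance $C|W|$ of $W$. Indeed, if $|W|<L/2$, then $\zeta_W=1$ outside the bounding box of $W$. Otherwise it is enough that the layer of the box meets $W$. Hence at most $C^n$ walls of size $n$ have a given box in their interior.
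\item The interiors of two non-giant walls $W,W'$ of one configuration are nested or disjoint. Indeed, $\zeta_W$ has a constant value $\eta_1$ along $W'$, and $\zeta_{W'}$ has a constant value $\eta_2$ along $W$. The set $\{\zeta_W=-\eta_1,\ \zeta_{W'}=-\eta_2\}$ has no boundary, so it is empty. Also $(\eta_1,\eta_2)\ne(-1,-1)$, because some layer misses both walls.
\end{enumerate}

Suppose there is no giant wall. The boxes are then partitioned into \emph{pieces} $S$ of two kinds. There are the maximal interiors $\Int W$, of size $|S|=|W|$. There are the single \emph{outer} boxes which lie in no interior, of size $|S|=1$. The function $\sigma_B\prod_W\zeta_W(B)$ is constant. So all outer boxes have the same label $\sigma_\infty$. The boxes just outside a maximal interior are outer. We split
\[
\cA=\cA_++\cA_-+\cA_{\rm giant}
\]
according to the value of $\sigma_\infty$ or the presence of a giant wall.

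\begin{prop}\label{decay}
Let $0<\Delta_1<\Delta$. For each $A$ the following hold when $\min(N,L,1/w_0)$ is large.
\begin{enumerate}
\item $|\cA_{\rm giant}|\le e^{-\Delta_1T}$.
\item If $Q\ne Q^\sigma$, where $Q^\sigma$ refers to flavor $a$, then $|\cA_\sigma|\le e^{10L^2-\Delta_1T}$.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{decay}}

\subsubsection{The tree expansion}

Let $\Omega_\sigma$ be the Fermi sea of $h_\sigma$ for flavor $a$. Expand $\Psi$ and $\Psi'$ in the occupation number basis of this flavor. At the cost of a factor $16^{L^2}$, we may assume that
\[
\Psi=F\Omega_\sigma\otimes\Phi,\qquad\Psi'=F'\Omega_\sigma\otimes\Phi' .
\]
Here $\Phi,\Phi'$ are unit vectors of the other flavors, and $F,F'$ are polynomials of norm one in the fields of flavor $a$. Each monomial in $F$ has charge $Q-Q^\sigma\ne0$. We regard $F$ and $F'^*$ as two additional pieces, the \emph{source} and the \emph{sink}. Each has size $L^2$ and consists of $L^2$ degenerate boxes, at time $0$ or $T$.

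Fix the labels, and expand in the $V_u^\sigma$ of \eqref{eq:split} by the Dyson series. It converges absolutely, since all spaces are finite dimensional. Each vertex belongs to a piece. In each term, Wick's theorem expresses the expectation over flavor $a$ through contractions $G_\sigma$. Multiply each contraction between distinct pieces $S,S'$ by a variable $y_{SS'}$.

The forest formula \cite{BK,AR} states that, for a polynomial $P$ in these variables,
\[
P(1,\dots,1)=\sum_{\text{forests }\mathcal F}\ \int_{[0,1]^{\mathcal F}}d\omega\ \Big(\prod_{SS'\in\mathcal F}\partial_{y_{SS'}}\Big)P\,(y^{\mathcal F}(\omega)).
\]
Here $y^{\mathcal F}_{SS'}(\omega)$ is the minimum of $\omega$ along the path from $S$ to $S'$, and is zero if there is no path. With ones on the diagonal, the matrix $y^{\mathcal F}(\omega)$ is positive semidefinite.

Let $\mathcal T$ be the tree of $\mathcal F$ which contains the source. Every vertex conserves charge and the source does not. So the term vanishes unless $\mathcal T$ contains the sink. This is the only use of the hypothesis $Q\ne Q^\sigma$. Summing over the forests on the remaining pieces sets $y=1$ among them again. The result does not depend on how the remaining boxes are divided into pieces.

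We now return to operators. Write $y_{SS'}=v_S\cdot v_{S'}$ with real unit vectors $v_S$, all pieces outside $\mathcal T$ having the same vector $v_0$. Introduce one copy $\psi^{(k)}$ of flavor $a$ for each coordinate of these vectors. Give each copy the Hamiltonian $h_\sigma$ and the initial and final state $\Omega_\sigma$. In the piece $S$, replace $\psi_a$ by $\sum_kv_S^k\psi^{(k)}$. This reproduces the interpolated contractions.

Each link of $\mathcal T$ contributes a factor $G_\sigma$ and removes one field at each of its ends. Resum the vertices from which no field has been removed. We obtain a time-ordered product with a self-adjoint Hamiltonian $H_j$ on each interval $[j,j+1]$, and with the differentiated vertices as insertions. In $H_j$ we subtract the Fermi sea energy of all the copies but one.

Suppose $k_B$ links end in the box $B$. They can be distributed among vertices in at most $C^{k_B}k_B!$ ways, and each insertion has norm at most $C$. Removing a field from $F$ or $F'^*$ is a graded commutator, which at most doubles the norm.

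\subsubsection{The sum over labels}

Fix a box $B_0$. Specify the pieces of $\mathcal T$, and also the piece containing $B_0$. The label configurations which have these pieces, have $\sigma_\infty=\sigma$ and have no giant wall are described by two conditions.
\begin{enumerate}
\item The specified walls are present, with label $\sigma$ on their outer side, and the specified outer boxes have label $\sigma$.
\item No wall of the following family $\mathfrak F$ is present. It consists of the giant walls, and of the walls whose interior contains a specified outer box or strictly contains a specified interior.
\end{enumerate}
By inclusion and exclusion, the indicator of the second condition is
\[
\sum_{\mathcal W\subset\mathfrak F}(-1)^{\#\mathcal W}\,1\{\text{all walls of $\mathcal W$ are present}\}.
\]
The presence of a wall depends only on the labels of the boxes which touch it. Once $\mathcal W$ is fixed, all unconstrained labels can be summed, and their insertions disappear.

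\subsubsection{The bound on one term}

Let $n$ be the number of outer boxes in $\mathcal T$ plus the total size of all the walls required to be present.

\begin{lemma}\label{term}
With the factors $G_\sigma$ removed, each of the time-ordered products above is bounded by $C\eta^n$, where $\eta=o(1)$. The same bound holds for the original amplitude $\cA$, with arbitrary unit vectors, restricted by the presence of given walls of total size $n$ and by conditions on the labels next to them and at $B_0$.
\end{lemma}

\begin{proof}
There are at most $n+1$ links and at most $Cn+1$ constrained labels. So factors $C^{n+1}$ are harmless, and we may fix these labels.

\emph{Energy.} Fix $j$. In each cell $u$, apply to the copies $\psi^{(k)}$ the reflection which exchanges $v_S$ and $v_0$, where $S$ is the piece containing $(u,j)$. Do nothing if $v_S=v_0$. This is a unitary transformation which commutes with all negligible operators.

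Let the combination $v_0$ play the role of flavor $a$. The transformed $H_j$ is then the sum of $H$, of non-negative Hamiltonians for the other copies, and of errors. The errors occur only where neighboring cells have different reflections. A product of two reflections differs from the identity by a matrix of rank at most two, so each error has norm at most $C$. In particular, there is no error in the bulk of an interior.

By Lemma \ref{null}, for any $n'$ well separated negligible operators and any $z_i\in[-R,R]$,
\begin{equation}\label{eq:slab}
H_j+\sum_iz_iY_i\ge E-Cn_j-n',\qquad\text{where }\sum_jn_j\le n .
\end{equation}

\emph{Small factors.} Each face of a required wall carries two label insertions $P_1,P_2$ with opposite signs. Their product vanishes at $x^\pm$.

Each outer box of $\mathcal T$ carries the label insertion $P_1=\frac12(1+\sigma O_u')$ and at least one differentiated vertex. By \eqref{eq:split}, that vertex is a bounded sum of terms. Each term has norm $o(1)$, or has as a factor a component $P_2$ of $X_u'-x^\sigma$. In the latter case $P_1P_2$ again vanishes at $x^\pm$.

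Select at least $cn$ of these faces and boxes, at mutual distances at least $20$. In each selected pair, both insertions lie in one interval $[j,j+1]$. Move them to a common time $s$, and average over $s$ in that interval.

Moving $P_i$ produces a time integral of $[H_j,P_i]=[H_\rest,P_i]+\mathcal O(1/N)$. It also produces a commutator of norm $\mathcal O(1/N)$ for each nearby insertion which is passed. No insertion is near two selected pairs, so the total number of terms is at most $C^{n+1}$. In each term, every selected face or box has either a factor $o(1)$ or an insertion
\[
\int_j^{j+1}k(s)\,Y(s)\,ds,\qquad |k|\le1,\quad Y\text{ negligible}.
\]

Such an insertion is the derivative at $z=0$ of the product in which $H_j$ is replaced by $H_j-zk(s)Y$. Apply Cauchy's estimate on the circles $|z|=R$, one for each insertion. The norm of an imaginary time evolution is controlled by the lower bound on the self-adjoint part of its generator. By \eqref{eq:slab}, the product is therefore at most $C^{n+1}$ on these circles, with $C$ independent of $R$.

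We obtain the bound $C^{n+1}(R^{-1}+o(1))^{cn}$. Since $R$ is arbitrary, the first claim follows. The second is the same argument with $H_j=H$.
\end{proof}

\subsubsection{Summation}

There are at most $TL^2C^n$ walls of size $n$. Inclusion and exclusion, together with Lemma \ref{term}, give
\[
|\cA_{\rm giant}|\le C\Big(\exp\Big(TL^2\sum_{n\ge L^2}(C\eta)^n\Big)-1\Big).
\]
As $T=AL^2$ and $\eta=o(1)$, this proves the first part of Proposition \ref{decay}.

We turn to $\cA_\sigma$. The sum over $\mathcal W$ contributes at most $\exp(\sum_{W\in\mathfrak F}\eta^{|W|})$, which is a bounded factor for each specified piece. The sum over the piece containing $B_0$ contributes a bounded factor.

Use \eqref{eq:G} with $\Delta_1<\Delta'<\Delta$. The path in $\mathcal T$ from source to sink spans the time $T$, and an intermediate piece $S$ spans at most the time $C|S|$. We can thus extract the factor $e^{-\Delta_1T}$, at a cost $C^{|S|}$ per intermediate piece. Each link between boxes $B,B'$ keeps a weight $Ce^{-c|B-B'|}$.

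The $k_B$ links which end in $B$ lead to distinct pieces. Their total length is therefore at least $ck_B^{4/3}-C$. So half of the remaining decay absorbs the factors $k_B!$. Each piece other than source and sink is left with a weight $\eta_1^{|S|}$, where $\eta_1=o(1)$. For every piece,
\[
\sum_{B\in S,\ B'\notin S}e^{-c|B-B'|}\le C|S|,\qquad\text{and}\qquad \sup_{B'}\sum_{S'\ni B'}(e\eta_1)^{|S'|}=o(1),
\]
where $S'$ runs over all possible outer boxes and interiors.

By induction on the depth, the sum over the trees of such pieces hanging from $S$ is at most $e^{|S|}$. Indeed, the sum over the sets of children of $S$ is at most $\exp(C|S|\,o(1))$.

Now cut the link which joins the sink to the part of $\mathcal T$ containing the source. The sum over this link is at most $CL^2$. The two remaining trees hang from source and sink, and each contributes at most $e^{L^2}$. Altogether
\[
|\cA_\sigma|\le CL^2\,(16e^2)^{L^2}e^{-\Delta_1T}\le e^{10L^2-\Delta_1T}.
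\]
This completes the proof of Proposition \ref{decay}.\qed

\subsection{Proof of Theorem \ref{main}(B) and (C)}

Choose $\Delta_1<\Delta$ and $A$ so that $\Delta_1-11/A\ge(1-\eps)\Delta$. Let $\Psi=\Psi'$ be an eigenvector of $H$ with energy $E'$ and with $Q_a\notin\{Q^+,Q^-\}$. Proposition \ref{decay} gives
\[
e^{-T(E'-E)}=\cA\le3e^{10L^2-\Delta_1T}.
\]
Hence $E'-E\ge(1-\eps)\Delta$. This holds for each flavor $a$, and Lemma \ref{onebody} gives the values of $Q^\pm$. We have proved (B) and the first assertion of (C).

Finally, let $\Psi=\Psi'$ be a ground state with a flux quantum in flavor $a=b$ and with $Q_b=Q^\sigma$. Then $\cA=1$. Since $Q^\sigma\ne Q^{-\sigma}$, Proposition \ref{decay} gives $\cA_{-\sigma}=o(1)$, and so $\cA_\sigma=1+o(1)$.

Take $B_0=(u,0)$. Weighting each label configuration by $\sigma_{B_0}$ gives $\langle\Psi,O_u'\Psi\rangle$. Moreover $\sigma_{B_0}=\sigma_\infty$, unless there is a giant wall or $B_0$ lies in an interior. Expand these exceptional events by inclusion and exclusion, as above. Every term contains a wall which is giant or encloses $B_0$. By Lemma \ref{term} they contribute $o(1)$, with either weight $\sigma_{B_0}$ or $\sigma_\infty$. Therefore
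\[
\langle\Psi,O_u\Psi\rangle=\cA_+-\cA_-+o(1)=\sigma+o(1).
\]
The proof of Theorem \ref{main} is complete.\qed

\end{document}
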